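\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ithm}{Theorem}
\renewcommand{\theithm}{\Alph{ithm}}
\newtheorem*{iprob}{Problem}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exam}[thm]{Example}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\Isom}{\mathrm{Is}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\inv}{^{-1}}
\newcommand{\fhi}{\varphi}
\newcommand{\ro}{\varrho}
\newcommand{\bet}{\beta_1^{(2)}}
\DeclareMathOperator{\arcosh}{arcosh}
\DeclareMathOperator{\tr}{tr}

\title{The $\log(2k-1)$ theorem in all dimensions}
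\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The $\log(2k-1)$ theorem bounds from below the displacements of the generators of a free Kleinian group. We extend it to hyperbolic spaces of every dimension and to discrete groups that are not free. In dimension three, we improve the constant $\log 3$ of Culler and Shalen.

The proofs use neither tameness nor deformations of the group. They rest on a limit of negative powers of the kernel $\cosh d$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Context}
Let $g_1,\dots,g_k$ be isometries of the hyperbolic space $\HH^n$ that freely generate a discrete group. They cannot all move a given point $o$ by a small amount. For $n=3$, this is quantified by the \emph{$\log(2k-1)$ theorem}: the displacements $d_i=d(o,g_io)$ satisfy
\begin{equation}\label{eq:ACCS}
\sum_{i=1}^k\frac1{1+e^{d_i}}\leq\frac12,
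\end{equation}
so that one of them is at least $\log(2k-1)$. Much of what is known about the relation between volume and homology of hyperbolic three-manifolds starts from this inequality.

Culler and Shalen~\cite{CS} obtained the bound $\log 3$ for two generators, and Anderson, Canary, Culler and Shalen~\cite{ACCS} treated $k$ generators. Both papers make a tameness assumption. It was removed by the solution of Marden's conjecture~\cite{Agol,CG}; see~\cite{ACS}. The argument transports the paradoxical decomposition of the free group to its Patterson measure. The hard part is to arrange that this measure is the round measure of the sphere. To that end the group is deformed to the boundary of Schottky space, where one appeals to the structure of the ends of three-manifolds.

No such theory is available when $n\geq4$; see the survey~\cite{Kap}. One can still work with the Patterson measure as it comes. This gives~\eqref{eq:ACCS} with $e^{\delta d_i}$ in place of $e^{d_i}$, where $\delta\leq n-1$ is the critical exponent (Hou~\cite{Hou}, Balacheff and Merlin~\cite{BM}). For $n=3$, that inequality only yields half of $\log(2k-1)$. In the plane, the optimal inequality was found by He and Wu~\cite{HW}.

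\medskip
This leaves three questions, to which we know of no earlier answer.
\begin{itemize}
\item Does the theorem hold at full strength in every dimension?
\item What becomes of it when the group is not free?
\item Can the constant $\log 3$ be replaced by an explicit larger one?
\end{itemize}
We answer all three.

\subsection{Formal statements}
For $n\geq2$ and $d\geq0$, set
\begin{equation}\label{eq:theta}
\theta_n(d)=c_n\int_{d/2}^\infty\frac{dr}{(\cosh r)^{n-1}},\qquad\text{where}\qquad \frac1{c_n}=\int_{-\infty}^\infty\frac{dr}{(\cosh r)^{n-1}}.
\end{equation}
This is the proportion of the sphere at infinity that an observer sees behind a hyperplane at distance $d/2$. Throughout, $o$ is an arbitrary point of $\HH^n$ and $d_i=d(o,g_io)$.

\begin{ithm}\label{thm:free}
If $g_1,\dots,g_k$ freely generate a discrete subgroup of $\Isom(\HH^n)$, then
$$\sum_{i=1}^k\theta_n(d_i)\leq\frac12 .$$
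\end{ithm}

Since $\theta_3(d)=1/(1+e^d)$, the case $n=3$ is exactly~\eqref{eq:ACCS}, and we obtain a short new proof of it. Since $\pi\theta_2(d)=\arccos\tanh(d/2)$, the case $n=2$ is the inequality of He and Wu.

For $k\geq 2$, let $m_n(k)$ be the infimum of $\max_id_i$ over all systems $(o,g_1,\dots,g_k)$ as in Theorem~\ref{thm:free}. The theorem determines $m_n(k)$ up to an additive error that depends neither on $n$ nor on $k$ (Proposition~\ref{prop:sharp}). For two generators it gives
\begin{equation}\label{eq:sqrt}
m_n(2)\geq\sqrt{\frac{\pi}{2(n-1)}},
\end{equation}
whereas the inequality involving the critical exponent gives $(\log3)/(n-1)$.

Freeness enters only through the first $\ell^2$-Betti number $\bet$, which is $k-1$ for the free group of rank $k$. Indeed, Theorem~\ref{thm:free} is a special case of the following statement, in which torsion and relations are allowed.

\begin{ithm}\label{thm:betti}
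If $g_1,\dots,g_k$ generate an infinite discrete subgroup $\Gamma$ of $\Isom(\HH^n)$, then
$$\sum_{i=1}^k\bigl(1-2\theta_n(d_i)\bigr)\geq\bet(\Gamma).$$
In particular, for $n=3$ we have $\sum_{i}\tanh(d_i/2)\geq-\chi(\Gamma)$, where $\chi$ is the rational Euler characteristic.
\end{ithm}

These inequalities treat the generators one at a time. The proof also gives an inequality that involves all of them jointly. It detects that round caps cannot tile the two-sphere, and this leads to the improvement in dimension three.

\begin{ithm}\label{thm:three}
If $g_1,g_2$ freely generate a discrete subgroup of $\Isom(\HH^3)$, then
$$\max(d_1,d_2)>\log(3.025).$$
\end{ithm}

The gain is small, but there is little room. The fibre group of the figure-eight knot complement has two free generators of displacement $\arcosh(7/4)$, see Example~\ref{ex:eight}. Thus
$$\log 3=1.0986\ldots\ <\ 1.1069\ <\ m_3(2)\ <\ 1.1589.$$

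\medskip
Our strategy is to leave the group as it is and to forget about its limit set. We apply the paradoxical decomposition \emph{inside} $\HH^n$, where it is available for every discrete group, to the probability densities proportional to $(\cosh d(o,\cdot))^{-t}$. The resulting inequalities only involve ratios of these densities. As $t$ decreases to $n-1$, the densities converge to the round measure at infinity and their ratios converge to Poisson kernels. The use of the paradoxical decomposition and of the measure of a spherical cap comes from~\cite{CS}. The limit is reminiscent of Patterson's construction~\cite{Pat}, with the volume of $\HH^n$ in place of an orbit.

\subsection{Further considerations}
The reason why the round measure can always be used is that discrete groups act amenably on the boundary~\cite{Zim}. Section~\ref{sec:PS} makes this precise and extends Theorem~\ref{thm:betti} to all semisimple groups. Amenability is also behind the familiar fact that the boundary representation of a discrete group is tempered; compare~\cite{Sha}. Combined with Kesten's theorem~\cite{Kes}, that fact would give a bound of the same order as~\eqref{eq:sqrt}, with a smaller constant. It does not give~\eqref{eq:ACCS}: for $n=3$ and $k=2$, it stops short of $0.95$.

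The dependence on $n$ of the Margulis constant of $\HH^n$ is discussed in Belolipetsky's survey~\cite{Bel}, which records an upper bound of order $1/\sqrt n$ due to Kapovich. We do not use this bound. The lower bound~\eqref{eq:sqrt} has the same order, but it concerns free groups, and Theorem~\ref{thm:betti} is empty when $\bet$ vanishes. We therefore do not settle the following.

\begin{iprob}
Is the Margulis constant of $\HH^n$, for arbitrary discrete groups, bounded below by a multiple of $1/\sqrt n$?
\end{iprob}

Nor do we know the exact value of $m_3(2)$.

\setcounter{tocdepth}{1}
\tableofcontents

\section{Notation and preliminaries}

\subsection{Powers of $\cosh d$}
We use the Klein model centred at $o$. Thus $\HH^n$ is the open unit ball of $\R^n$, the sphere at infinity is $\bS^{n-1}$, and the point at distance $r$ from $o$ in the direction $\zeta$ is $z=(\tanh r)\zeta$.

Let $p$ be the point at distance $d$ from $o$ in the direction $e$. The hyperbolic law of cosines gives
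\begin{equation}\label{eq:R}
R_p(z):=\frac{\cosh d(o,z)}{\cosh d(p,z)}=\frac1{\cosh d-\langle e,z\rangle\sinh d}.
\end{equation}
The right hand side is continuous on the \emph{closed} ball and takes its values in $[e^{-d},e^d]$.

We denote by $\nu_p$ the visual probability measure of $p$ on $\bS^{n-1}$, so that $\nu_o$ is the round measure and $g\nu_p=\nu_{gp}$ for every isometry $g$. The restriction of $R_p^{n-1}$ to $\bS^{n-1}$ is the Poisson kernel. That is, we have
$$\nu_p=R_p^{n-1}\,\nu_o,$$
and the function $p\mapsto R_p(\zeta)^{n-1}$ is harmonic on $\HH^n$ for each $\zeta\in\bS^{n-1}$.

For $t>n-1$, define
$$\fhi^t_p(z)=C_t\,\bigl(\cosh d(p,z)\bigr)^{-t},$$
where $C_t$ is chosen so that the integral of $\fhi^t_p$ against the hyperbolic volume is $1$. Note that $\fhi_{gp}^t=\fhi_p^t\circ g\inv$ and $\fhi^t_p=R_p^t\,\fhi^t_o$.

\subsection{The function $\theta_n$}
We write $a_+=\max(a,0)$.

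\begin{lem}\label{lem:cap}
If $d(o,p)=d$, then
$$\int_{\bS^{n-1}}\bigl(1-R_p^{n-1}\bigr)_+\,d\nu_o=1-2\theta_n(d).$$
\end{lem}

\begin{proof}
We can assume $d>0$. By~\eqref{eq:R}, the set where $R_p>1$ is the cap
$$K=\{\zeta:\langle e,\zeta\rangle>\tanh(d/2)\}.$$
Under $\nu_o$, the coordinate $x=\langle e,\zeta\rangle$ has a density proportional to $(1-x^2)^{(n-3)/2}$. The substitution $x=\tanh r$ shows that $\nu_o(K)=\theta_n(d)$.

The cap $K$ is bounded by the perpendicular bisector of $o$ and $p$. The reflection in this bisector exchanges $o$ with $p$, and it exchanges $K$ with its complement $K^c$ up to a null set. Hence $\nu_p(K^c)=\theta_n(d)$. The integral of the statement is $\nu_o(K^c)-\nu_p(K^c)$, and the lemma follows.
\end{proof}

The angular radius $\ro$ of this cap satisfies
\begin{equation}\label{eq:radius}
\cos\ro=\tanh(d/2),\qquad\text{equivalently}\qquad\tan(\ro/2)=e^{-d/2}.
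\end{equation}

\section{Inequalities on a countable group}\label{sec:group}

In this section $\Gamma$ is an infinite group generated by $g_1,\dots,g_k$. It acts on $\ell^1(\Gamma)$ by $(gu)(\gamma)=u(g\inv\gamma)$, and $\|\cdot\|$ denotes the $\ell^1$-norm.

\subsection{Isoperimetry}
The first inequality is the functional form of a theorem of Lyons, Pichot and Vassout~\cite{LPV}. We include the proof, which is short. For $\ell^2$-Betti numbers and the von Neumann dimension $\dim_\Gamma$, we refer to~\cite{Lueck}.

\begin{lem}\label{lem:iso}
Every non-negative $u\in\ell^1(\Gamma)$ satisfies
$$\sum_{i=1}^k\bigl\|(u-g_iu)_+\bigr\|\geq\bet(\Gamma)\,\|u\|.$$
\end{lem}

\begin{proof}
Apply the layer-cake formula to the finite sets $\{u>\tau\}$, where $\tau>0$. This reduces the statement to the case where $u$ is the indicator function of a finite set $A$.

Consider the Cayley graph with one edge from $\gamma$ to $g_i\gamma$ for each pair $(\gamma,i)$. Let $N$ be the number of edges with both ends in $A$. Then
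$$\sum_i|A\setminus g_iA|=k|A|-N,$$
and we have to prove that $N\leq(k-\bet(\Gamma))\,|A|$. If the $g_i$ are free generators, this is the inequality $N\leq|A|$, which holds because the graph is a tree.

In general, let $Z$ be the closure of the space of finite cycles in the $\ell^2$-space of the edges, and let $\Pi$ be the orthogonal projection to $Z$. Since $\Gamma$ is infinite, we have $\bet(\Gamma)=k-1-\dim_\Gamma Z$. The cycles supported on our $N$ edges form a subspace of $Z$ of dimension at least $N-|A|$. Therefore the sum of $\langle\Pi e,e\rangle$ over these edges is at least $N-|A|$. On the other hand, the same sum over all the edges that start in $A$ is $|A|\dim_\Gamma Z$, and its terms are non-negative. Thus $N\leq(1+\dim_\Gamma Z)\,|A|$, as required.
\end{proof}

\subsection{The paradoxical decomposition}
Let $S$ be the set of the $2k$ letters $g_i^{\pm1}$.

\begin{lem}\label{lem:paradox}
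If $g_1,\dots,g_k$ generate $\Gamma$ freely, then every non-negative $u\in\ell^1(\Gamma)$ satisfies
$$\Bigl\|\max_{s\in S}\,su\Bigr\|\geq(2k-1)\,\|u\|.$$
\end{lem}

\begin{proof}
Let $W_s$ be the set of reduced words that begin with $s$. These sets are disjoint, and $s\inv W_s$ is the complement of $W_{s\inv}$. Hence
$$\Bigl\|\max_{s}\,su\Bigr\|\geq\sum_{s}\sum_{\gamma\in W_s}u(s\inv\gamma)=\sum_s\Bigl(\|u\|-\sum_{\gamma\in W_{s\inv}}u(\gamma)\Bigr)\geq(2k-1)\,\|u\|.\qedhere$$
\end{proof}

\section{From the group to the sphere}

\subsection{A transfer principle}
Both lemmas of Section~\ref{sec:group} have the same form: a homogeneous function of finitely many translates of $u$ has a non-negative sum. Any inequality of this form passes to the visual measures.

\begin{prop}\label{prop:transfer}
Let $\Gamma$ be a discrete subgroup of $\Isom(\HH^n)$ and let $h_1,\dots,h_m\in\Gamma$. Let $\Psi\colon\R_+^m\to\R$ be continuous and positively homogeneous of degree one. Suppose that
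\begin{equation}\label{eq:hyp}
\sum_{\gamma\in\Gamma}\Psi\bigl((h_1u)(\gamma),\dots,(h_mu)(\gamma)\bigr)\geq0
\end{equation}
holds for every non-negative $u\in\ell^1(\Gamma)$. Then
$$\int_{\bS^{n-1}}\Psi\bigl(R_{h_1o}^{n-1},\dots,R_{h_mo}^{n-1}\bigr)\,d\nu_o\geq0.$$
\end{prop}

\begin{proof}
We have $|\Psi(a)|\leq C\sum_j a_j$ for some constant $C$, so all the sums and integrals below converge absolutely.

The fixed set of a non-trivial isometry has zero volume. Since $\Gamma$ is discrete, there is therefore a Borel set $D\subseteq\HH^n$ whose translates are disjoint and cover $\HH^n$ up to a null set. Fix $t>n-1$. For $x\in D$, define $u_x(\gamma)=\fhi_o^t(\gamma x)$. The integral of $\|u_x\|$ over $D$ is $1$, and thus $u_x\in\ell^1(\Gamma)$ for almost every $x$. Moreover,
$$(hu_x)(\gamma)=\fhi_o^t(h\inv\gamma x)=\fhi^t_{ho}(\gamma x)\qquad(h,\gamma\in\Gamma).$$
Apply~\eqref{eq:hyp} to $u_x$ and integrate over $D$. By homogeneity, we obtain
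\begin{equation}\label{eq:interior}
0\leq\int_{\HH^n}\Psi\bigl(\fhi^t_{h_1o},\dots,\fhi^t_{h_mo}\bigr)\,d\vol=\int_{\HH^n}\Psi\bigl(R^t_{h_1o},\dots,R^t_{h_mo}\bigr)\,\fhi_o^t\,d\vol .
\end{equation}

Now let $t$ decrease to $n-1$. The integral $\int_0^\infty(\tanh r)^{n-1}\,dr$ diverges, so $C_t$ tends to zero. Hence the probability measures $\fhi^t_o\,\vol$ leave every compact subset of $\HH^n$. They are invariant under the rotations about $o$, and so they converge weakly to $\nu_o$ as measures on the closed ball. By~\eqref{eq:R}, each function $R_p^t$ converges uniformly on the closed ball to the continuous function $R_p^{n-1}$. We can thus pass to the limit in~\eqref{eq:interior}.
\end{proof}

\subsection{Proof of the inequalities}

\begin{proof}[Proof of Theorems~\ref{thm:free} and~\ref{thm:betti}]
Apply Proposition~\ref{prop:transfer} to the elements $1,g_1,\dots,g_k$ and to the function
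$$\Psi(a_0,a_1,\dots,a_k)=\sum_{i=1}^k(a_0-a_i)_+-\bet(\Gamma)\,a_0 .$$
The hypothesis~\eqref{eq:hyp} is Lemma~\ref{lem:iso}. Since $R_o=1$, Lemma~\ref{lem:cap} turns the conclusion into
$$\sum_{i=1}^k\bigl(1-2\theta_n(d_i)\bigr)\geq\bet(\Gamma).$$
When the $g_i$ are free generators, the right hand side is $k-1$ and this is Theorem~\ref{thm:free}.

Suppose now that $n=3$. Then $1-2\theta_3(d)=\tanh(d/2)$, and it remains to check that $\bet(\Gamma)\geq-\chi(\Gamma)$. Both quantities are multiplicative under passage to finite index subgroups. By Selberg's lemma we can therefore assume that $\Gamma$ is torsion-free and preserves the orientation. By Scott's core theorem~\cite{Scott}, the manifold $\HH^3/\Gamma$ is either closed or homotopy equivalent to a finite two-dimensional complex. In the first case $\chi(\Gamma)=0$. In the second case $\chi(\Gamma)=\beta_2^{(2)}(\Gamma)-\bet(\Gamma)$. The inequality holds in both cases.
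\end{proof}

The paradoxical decomposition gives the joint inequality announced in the introduction.

\begin{thm}\label{thm:max}
If $g_1,\dots,g_k$ freely generate a discrete subgroup of $\Isom(\HH^n)$, then
$$\int_{\bS^{n-1}}\max_{s\in S}R_{so}^{n-1}\,d\nu_o\geq2k-1.$$
\end{thm}

\begin{proof}
Apply Proposition~\ref{prop:transfer} to the elements of $\{1\}\cup S$ and to the function $\max_{s\in S}a_s-(2k-1)a_0$, where $a_0$ is the variable attached to the identity. The hypothesis~\eqref{eq:hyp} is Lemma~\ref{lem:paradox}.
\end{proof}

\subsection{Dependence on the dimension}

\begin{cor}\label{cor:dim}
In the situation of Theorem~\ref{thm:betti}, we have
$$\sum_{i=1}^kd_i\geq\sqrt{\frac{2\pi}{n-1}}\;\bet(\Gamma).$$
In particular, \eqref{eq:sqrt} holds.
\end{cor}

\begin{proof}
By~\eqref{eq:theta}, we have $1-2\theta_n(d)\leq c_nd$. In terms of Euler's Gamma function,
$$c_n=\frac{\Gamma(x+\frac12)}{\sqrt\pi\,\Gamma(x)},\qquad\text{where } x=\frac{n-1}2 .$$
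Logarithmic convexity gives $\Gamma(x+\frac12)^2\leq\Gamma(x)\Gamma(x+1)=x\,\Gamma(x)^2$, and hence $c_n\leq\sqrt{x/\pi}$.
\end{proof}

For $k\geq2$, define $r_n(k)$ by $\theta_n(r_n(k))=1/(2k)$. For instance, $r_3(k)=\log(2k-1)$.

\begin{prop}\label{prop:sharp}
For all $n,k\geq2$ we have
$$r_n(k)\leq m_n(k)\leq r_n(k)+2\log(1+\sqrt2).$$
\end{prop}

\begin{proof}
The first inequality follows from Theorem~\ref{thm:free}, since $\theta_n$ is decreasing.

Let $\ro<\pi/2$ be the angular radius of a cap of measure $1/(2k)$. Choose a maximal subset of $\bS^{n-1}$ with mutual distances at least $\ro$. The caps of radius $\ro$ around its points cover the sphere, so it has at least $2k$ points. We thus find $2k$ disjoint open caps of radius $\ro/2$. By~\eqref{eq:radius}, they bound $2k$ disjoint open half-spaces $H_i^\pm$ at distance $d/2$ from $o$, where $e^{-d/2}=\tan(\ro/4)$.

Let $g_i$ be an isometry that fixes $o$ and maps $H_i^-$ to $H_i^+$, followed by the reflection in the boundary of $H_i^+$. Then $d(o,g_io)=d$. The ping-pong lemma shows that the $g_i$ freely generate a discrete group. Finally, since $\tan(\pi/8)=\sqrt2-1$, we have
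$$e^{(d-r_n(k))/2}=\frac{\tan(\ro/2)}{\tan(\ro/4)}=\frac2{1-\tan^2(\ro/4)}\leq1+\sqrt2 .\qedhere$$
\end{proof}

\begin{rem}
For $n=2$ we can take $2k$ arcs that tile the circle, and therefore $m_2(k)=r_2(k)$. At the other extreme, $(\cosh(r/\sqrt n))^{1-n}$ converges to $e^{-r^2/2}$. For fixed $k$, it follows that $\frac12\sqrt n\,r_n(k)$ converges to the Gaussian quantile of order $1-1/(2k)$. In particular, $\liminf_n\sqrt n\,m_n(2)>1.34$.
\end{rem}

\section{Beyond \texorpdfstring{$\log3$}{log 3}}

\subsection{Four points on the two-sphere}
We shall use the case of four points in the moment theorem of L.~Fejes T\'oth; see~\cite[Ch.~V]{FT1} or~\cite{FT2}. It states the following. \emph{Let $f$ be a continuous decreasing function on $[0,\pi]$. Among all choices of $e_1,\dots,e_4\in\bS^2$, the integral
$$\int_{\bS^2}\max_jf\bigl(\angle(e_j,\zeta)\bigr)\,d\nu_o(\zeta)$$
is largest when the $e_j$ are the vertices of a regular tetrahedron.}

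For Poisson kernels, this maximum has a closed form. Given $d>0$, define $r,u>0$ and $\psi\in(0,\pi)$ by
\begin{equation}\label{eq:rupsi}
\sinh r=\sqrt{\tfrac23}\,\sinh d,\qquad\tanh u=\frac{\tanh d}{\sqrt3},\qquad\tan\frac\psi2=e^u\sqrt{2-\sqrt3}.
\end{equation}

\begin{lem}\label{lem:tetra}
If $p_1,\dots,p_4\in\HH^3$ are at distance at most $d$ from $o$, then
$$\int_{\bS^2}\max_jR_{p_j}^2\,d\nu_o\leq1+\frac6\pi\,\psi\tanh r .$$
\end{lem}

\begin{proof}
The Poisson kernel is harmonic in $p$. Hence the integral is a continuous subharmonic function of each $p_j$ when the other three points are fixed. By the maximum principle, we can move the points one at a time to the sphere of radius $d$ without decreasing it. Next, apply the moment theorem to
$$f(\alpha)=(\cosh d-\cos\alpha\,\sinh d)^{-2}.$$
We are reduced to the case where the directions $e_j$ of the points $p_j$ form a regular tetrahedron.

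The Voronoi cells of the $e_j$ are four equilateral triangles with angles $2\pi/3$. Each of them splits into six congruent right triangles. Let $\Delta=ABC$ be one of these, where $A=e_1$ is the centre of the cell, $B$ is a vertex and $C$ is the midpoint of a side. Its angles at $A$, $B$ and $C$ are $\pi/3$, $\pi/3$ and $\pi/2$. Its two legs have the same length $a$, with $\cos a=1/\sqrt3$. Writing $p=p_1$, we have
\begin{equation}\label{eq:24}
\int_{\bS^2}\max_jR_{p_j}^2\,d\nu_o=24\,\nu_p(\Delta).
\end{equation}

We compute $\nu_p(\Delta)$ with the Gauss--Bonnet formula on the visual sphere of $p$. The angles of $\Delta$ are unchanged, because a change of observer is conformal. The sides $AB$ and $AC$ remain geodesic, because the planes $oAB$ and $oAC$ contain $p$.

Let $q$ be the projection of $p$ to the plane $oBC$. This plane is orthogonal to the plane $oAC$, so $q$ lies on the ray $oC$. The triangle $oqp$ has a right angle at $q$, the angle $a$ at $o$, and a hypotenuse of length $d$. Therefore
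$$\sinh d(p,q)=\sin a\,\sinh d,\qquad\tanh d(o,q)=\cos a\,\tanh d.$$
In other words, $d(p,q)=r$ and $d(o,q)=u$. The angle between $B$ and $C$ is $a$ when seen from $o$. Moving the observer by $u$ towards $C$ multiplies the tangent of half this angle by $e^u$. As $\tan(a/2)=\sqrt{2-\sqrt3}$, the angle between $B$ and $C$ seen from $q$ is $\psi$.

Seen from $p$, the plane $oBC$ bounds a cap whose angular radius has cosine $\tanh r$, by~\eqref{eq:radius}. The side $BC$ is an arc of the boundary of this cap and subtends the angle $\psi$ at its centre. The triangle $\Delta$ lies outside the cap. Thus the total geodesic curvature of $BC$, as a side of $\Delta$, is $-\psi\tanh r$. We conclude that
$$4\pi\,\nu_p(\Delta)=\Bigl(\frac\pi3+\frac\pi3+\frac\pi2-\pi\Bigr)+\psi\tanh r=\frac\pi6+\psi\tanh r .$$
Together with~\eqref{eq:24}, this proves the lemma.
\end{proof}

\subsection{The new constant}

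\begin{proof}[Proof of Theorem~\ref{thm:three}]
Set $d=\log(3.025)$ and suppose that $d_1,d_2\leq d$. Then the four points $g_i^{\pm1}o$ are at distance at most $d$ from $o$. Theorem~\ref{thm:max} and Lemma~\ref{lem:tetra} imply
$$\psi\tanh r\geq\frac\pi3 .$$
However, we have $\sinh^2d<1.81498$ and $\tanh d<0.80297$. From~\eqref{eq:rupsi} we get successively
$$\tanh r<0.74,\qquad\tanh u<0.4636,\qquad\tan\frac\psi2<0.8551,\qquad\psi<1.415 .$$
Hence $\psi\tanh r<1.0471<\pi/3$, which is a contradiction.
\end{proof}

Recall that $\mu$ is a \emph{Margulis number} of $M=\HH^3/\Gamma$ if any two elements of $\Gamma$ that move some point by less than $\mu$ commute. Under the hypothesis below, Culler and Shalen's method gives the Margulis number $\log3$.

\begin{cor}
Let $M$ be a closed orientable hyperbolic three-manifold. Suppose that every two-generator subgroup of $\pi_1(M)$ has infinite index, as is the case when the first Betti number of $M$ is at least three. Then $\log(3.025)$ is a Margulis number of $M$.
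\end{cor}

\begin{proof}
By a theorem of Jaco and Shalen~\cite[VI.4.1]{JS}, a two-generator subgroup of infinite index of $\pi_1(M)$ is free or abelian. Two elements that do not commute are therefore free generators of a discrete group, and Theorem~\ref{thm:three} applies.
\end{proof}

\begin{exam}\label{ex:eight}
Put $x=(3+i\sqrt3)/2$. The fibre group of the figure-eight knot complement is a discrete free subgroup of $\mathbf{PSL}_2(\C)$. It has generators $g_1,g_2$ with $\tr g_1=x$, $\tr g_2=\bar x$ and $\tr g_1g_2=x$; see~\cite{Jor}. These three traces determine the pair up to conjugacy.

Choose $w$ with $w^2=x^2/4-1$, so that $|w|^2=\sqrt{13}/4$. Choose $\tau\in(0,1)$ with $\tau^2+\tau^{-2}=8/\sqrt{13}$, so that $\tau^{-2}-\tau^2=\sqrt{12/13}$. Then the matrices
$$g_1=\begin{pmatrix}x/2&w\tau\\ w/\tau&x/2\end{pmatrix},\qquad g_2=\begin{pmatrix}\bar x/2&i\bar w/\tau\\ -i\bar w\tau&\bar x/2\end{pmatrix}$$
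have determinant $1$ and the required traces. If $o$ is the point fixed by $\mathbf{SU}(2)$, then $2\cosh d(o,go)$ is the sum of the squared moduli of the entries of $g$. For both matrices this sum is $3/2+2$. Therefore $m_3(2)\leq\arcosh(7/4)$.
\end{exam}

\section{Other groups and other measures}\label{sec:PS}

The densities $\fhi_o^t$ make the amenability of the boundary action explicit. If we use amenability in the abstract instead, then neither the hyperbolic space nor the round measure is needed. In this section $\|\cdot\|$ denotes the total variation norm, so that two probability measures are at distance at most $2$.

\begin{thm}\label{thm:general}
Let $G$ be a second countable locally compact group and let $P<G$ be a closed amenable subgroup. If $g_1,\dots,g_k$ generate an infinite discrete subgroup $\Gamma<G$, then every Borel probability measure $\nu$ on $G/P$ satisfies
$$\frac12\sum_{i=1}^k\|\nu-g_i\nu\|\geq\bet(\Gamma).$$
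\end{thm}

\begin{proof}
We first consider a probability measure $\mu$ on $G$ itself. A Borel fundamental domain $D$ identifies $G$ with $\Gamma\times D$, where $\Gamma$ acts on the first factor. Disintegrate $\mu$ over $D$ and apply Lemma~\ref{lem:iso} in each fibre. This gives
\begin{equation}\label{eq:onG}
\frac12\sum_{i=1}^k\|\mu-g_i\mu\|\geq\bet(\Gamma).
\end{equation}

The next step is the usual proof that $G$ acts amenably on $G/P$; compare~\cite{Zim}. By Reiter's condition, there are probability measures $m_j$ on $P$ such that $\|pm_j-m_j\|\to0$ for every $p\in P$. Choose a Borel section $\sigma\colon G/P\to G$ and write $g\sigma(\xi)=\sigma(g\xi)c(g,\xi)$ with $c(g,\xi)\in P$. To a finite signed measure $\lambda$ on $G/P$, associate the measure
$$\Phi_j\lambda=\int_{G/P}\sigma(\xi)m_j\,d\lambda(\xi)$$
on $G$. The map $\Phi_j$ is linear, preserves probability measures and does not increase the norm. By dominated convergence, we have
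$$\|g\Phi_j\nu-\Phi_j(g\nu)\|\leq\int_{G/P}\|c(g,\xi)m_j-m_j\|\,d\nu(\xi)\longrightarrow0$$
for every $g\in G$. Therefore
$$\limsup_{j\to\infty}\|\Phi_j\nu-g\Phi_j\nu\|\leq\|\nu-g\nu\|,$$
and it only remains to apply~\eqref{eq:onG} to $\mu=\Phi_j\nu$.
\end{proof}

For instance, let $G$ be a semisimple Lie group with finite centre, let $P$ be a minimal parabolic subgroup and let $\nu$ be invariant under a maximal compact subgroup. Then $\|\nu-g\nu\|$ depends only on the Cartan projection of $g$. We obtain a version of Theorem~\ref{thm:betti} for every symmetric space of non-compact type.

\begin{rem}
Return to a non-elementary discrete group $\Gamma<\Isom(\HH^n)$ of critical exponent $\delta$, and take for $\nu$ its Patterson measure based at $o$. The density of $g_i\nu$ with respect to $\nu$ lies between $e^{-\delta d_i}$ and $e^{\delta d_i}$, which implies $\frac12\|\nu-g_i\nu\|\leq\tanh(\delta d_i/2)$. Hence
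$$\sum_{i=1}^k\tanh(\delta d_i/2)\geq\bet(\Gamma).$$
For free generators, this is the inequality of~\cite{Hou,BM}. Thus that inequality and the $\log(2k-1)$ theorem are the same statement, applied to two different measures on the sphere.
\end{rem}

\begin{thebibliography}{99}

\bibitem{Agol}
I.~Agol, \emph{Tameness of hyperbolic 3-manifolds}, preprint, arXiv:math/0405568.

\bibitem{ACS}
I.~Agol, M.~Culler and P.~B. Shalen, \emph{Singular surfaces, mod 2 homology, and hyperbolic volume, I}, Trans. Amer. Math. Soc. \textbf{362} (2010).

\bibitem{ACCS}
J.~W. Anderson, R.~D. Canary, M.~Culler and P.~B. Shalen, \emph{Free Kleinian groups and volumes of hyperbolic 3-manifolds}, J. Differential Geom. \textbf{43} (1996).

\bibitem{BM}
F.~Balacheff and L.~Merlin, \emph{A curvature-free $\mathrm{Log}(2k-1)$ theorem}, Proc. Amer. Math. Soc. \textbf{151} (2023).

\bibitem{Bel}
M.~Belolipetsky, \emph{Hyperbolic orbifolds of small volume}, Proceedings of the International Congress of Mathematicians (Seoul, 2014), Vol.~II.

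\bibitem{CG}
D.~Calegari and D.~Gabai, \emph{Shrinkwrapping and the taming of hyperbolic 3-manifolds}, J. Amer. Math. Soc. \textbf{19} (2006).

\bibitem{CS}
M.~Culler and P.~B. Shalen, \emph{Paradoxical decompositions, 2-generator Kleinian groups, and volumes of hyperbolic 3-manifolds}, J. Amer. Math. Soc. \textbf{5} (1992).

\bibitem{FT1}
L.~Fejes T\'oth, \emph{Lagerungen in der Ebene, auf der Kugel und im Raum}, Springer, 1953.

\bibitem{FT2}
L.~Fejes T\'oth, \emph{Regular figures}, Pergamon Press, 1964.

\bibitem{HW}
Y.~M. He and C.~Wu, \emph{On the displacement of generators of free Fuchsian groups}, Geom. Dedicata \textbf{200} (2019).

\bibitem{Hou}
Y.~Hou, \emph{Critical exponent and displacement of negatively curved free groups}, J. Differential Geom. \textbf{57} (2001).

\bibitem{JS}
W.~H. Jaco and P.~B. Shalen, \emph{Seifert fibered spaces in 3-manifolds}, Mem. Amer. Math. Soc. \textbf{21} (1979), no.~220.

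\bibitem{Jor}
T.~J{\o}rgensen, \emph{Compact 3-manifolds of constant negative curvature fibering over the circle}, Ann. of Math. \textbf{106} (1977).

\bibitem{Kap}
M.~Kapovich, \emph{Kleinian groups in higher dimensions}, in: Geometry and dynamics of groups and spaces, Progr. Math. \textbf{265}, Birkh\"auser, 2008.

\bibitem{Kes}
H.~Kesten, \emph{Symmetric random walks on groups}, Trans. Amer. Math. Soc. \textbf{92} (1959).

\bibitem{Lueck}
W.~L\"uck, \emph{$L^2$-invariants: theory and applications to geometry and $K$-theory}, Springer, 2002.

\bibitem{LPV}
R.~Lyons, M.~Pichot and S.~Vassout, \emph{Uniform non-amenability, cost, and the first $\ell^2$-Betti number}, Groups Geom. Dyn. \textbf{2} (2008).

\bibitem{Pat}
S.~J. Patterson, \emph{The limit set of a Fuchsian group}, Acta Math. \textbf{136} (1976).

\bibitem{Scott}
G.~P. Scott, \emph{Compact submanifolds of 3-manifolds}, J. London Math. Soc. (2) \textbf{7} (1973).

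\bibitem{Sha}
Y.~Shalom, \emph{Rigidity, unitary representations of semisimple groups, and fundamental groups of manifolds with rank one transformation group}, Ann. of Math. \textbf{152} (2000).

\bibitem{Zim}
R.~J. Zimmer, \emph{Ergodic theory and semisimple groups}, Birkh\"auser, 1984.

\end{thebibliography}

\end{document}
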